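\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Eb}{\overline{\mathbb{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\dist}{\mathrm{dist}}

\title{General block models with many communities:\\ mixing times and the Kesten--Stigum bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We locate the computational threshold of sparse stochastic block models with up to $n^{1-\eps}$ communities, for every connectivity matrix whose symmetries act transitively on the communities. Let $d$ be the average degree, and let $\lambda$ and $\tmix$ be the second eigenvalue and the uniform mixing time of the Markov chain that the matrix defines. Membership in a common community can be tested in polynomial time if $d\lambda^2>1$, which is the Kesten--Stigum (KS) condition, or if $\tmix>\log_d n$. Below the KS bound, the test is breadth-first search. When both inequalities are reversed, no polynomial of degree $n^{\Omega(1)}$ correlates with any function of two labels. Thus the threshold depends on the whole spectrum, through $\sum_{i\ge2}|\lambda_i|^{\log_d n}$.

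For the symmetric model with $n^\chi$ communities, the threshold is exactly $d\lambda^{\min\{2,1/\chi\}}=1$, which answers a question of Chin, Mossel, Sohn and Wein. Without symmetry, the critical number of communities drops from $n^{1/2}$ to $n^{1/3}$. The KS bound is a low-degree barrier for all connectivity matrices bounded away from zero up to that point, and it can be crossed with $n^{1/3+\eps}$ communities.
\end{abstract}

\section{Introduction}

In a \emph{stochastic block model}, each of $n$ vertices carries one of $q$ hidden labels, and a connectivity matrix gives the probability of an edge between each pair of labels. When $q$ and the average degree $d$ are fixed, the onset of efficient inference is governed by a single eigenvalue $\lambda$ of this matrix. Decelle, Krzakala, Moore and Zdeborov\'a~\cite{DKMZ} predicted that it occurs at the \emph{Kesten--Stigum (KS) bound} $d\lambda^2=1$. Algorithms above the bound were found for two communities in~\cite{Mas,MNS,BLM} and for general matrices by Abbe and Sandon~\cite{AS18}. Sohn and Wein~\cite{SW25} proved that low-degree polynomials fail below it.

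Chin, Mossel, Sohn and Wein~\cite{CMSW} discovered that this picture changes when $q=n^\chi$. They studied the \emph{symmetric} model, which has one edge probability inside communities and another across them. For $\chi<1/2$ they showed that the KS bound is still the threshold. For $\chi>1/2$ they gave an algorithm that works when $d\lambda^{1/\chi}>C(\log d)^2$, and asked whether the transition occurs near this point and whether it is sharp. Carpentier, Giraud and Verzelen~\cite{CGV1,CGV2} confirmed the location up to factors polylogarithmic in $n$, also in denser graphs, and asked for its exact value.

These thresholds are specific to the symmetric model, where all nontrivial eigenvalues coincide. A large system of communities may instead be nested, overlapping, or arranged along another graph. Its spectrum then has many scales, and $q$ and $\lambda$ no longer describe it. We therefore ask:
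\begin{quotation}
\centering\emph{What replaces the KS bound for a general connectivity matrix with many communities?}
\end{quotation}
We answer this for all \emph{homogeneous} models, in which every community plays the same role. There is exactly one other way for low-degree polynomials to succeed. It becomes available when the Markov chain on the communities takes longer to mix than $\log_d n$, the typical distance in the graph. We also show that this criterion needs homogeneity, and we find how many communities the KS bound can tolerate without it.

\subsection{Main results}

Let $K\in[0,\infty)^{q\times q}$ be a symmetric matrix whose rows average to $1$. The labels $\sigma_1,\dots,\sigma_n$ are independent and uniform in $[q]$. Given the labels, each edge $uv$ of the graph $G$ is present independently with probability $\frac dnK(\sigma_u,\sigma_v)$. We write $Y_{uv}$ for its indicator. Throughout, $d>1$ and $\eps\in(0,1)$ are fixed, $q$ and $K$ may depend on $n$, and $n$ is large. Positive constants $c,C,\delta$ depend only on the fixed parameters. Algorithms know $d$ and $K$.

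The matrix $P=K/q$ is the transition matrix of a Markov chain on the communities. Write its eigenvalues as $1=\lambda_1,\lambda_2,\dots,\lambda_q$, and put
\[
\lambda=\max_{i\ge2}|\lambda_i|,\qquad T(t)=\sum_{i\ge2}|\lambda_i|^t,\qquad \tmix=\inf\{t>0:T(t)\le1\}.
\]

\begin{definition}
A \emph{symmetry} is a permutation $\pi$ of $[q]$ with $K(\pi x,\pi y)=K(x,y)$ for all $x,y$. The model is \emph{homogeneous} if the symmetries act transitively on $[q]$.
\end{definition}

For example, $P$ may be a symmetric random walk on any finite group. In a homogeneous model, $T(t)=\max_{x,y}|qP^t(x,y)-1|$ for even $t$, so $\tmix$ is the uniform mixing time of $P$ up to rounding.

A general model may have labels that cannot be told apart, so we measure success on pairs of vertices. Let $\P$ be the law of $G$, and let $\P_{xy}$ be its law given $\sigma_1=x$ and $\sigma_2=y$. In a homogeneous model $\P_{xx}$ does not depend on $x$, and we call it $\P_=$. Define the \emph{degree-$D$ separation}
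\[
\Sep_{\le D}=\max_{x,y}\ \sup_{f\in\mathbb R[Y]_{\le D}}\frac{|\E_{xy}f-\E f|}{\sqrt{\E_{xy}f^2+\E f^2}}.
\]
For any centered function $g$ of two labels and any $f$ of degree at most $D$, Cauchy--Schwarz gives
\[
\E[g(\sigma_1,\sigma_2)f]=\frac1{q^2}\sum_{x,y}g(x,y)(\E_{xy}f-\E f)\le\sqrt2\,\Sep_{\le D}\,\|g\|_2\|f\|_2 .
\]
Hence $\sqrt2\,\Sep_{\le D}$ bounds the low-degree correlation~\cite{SW22} with every such $g$. This includes the target $\one\{\sigma_1=\sigma_2\}-1/q$ of~\cite{CMSW,CGV1}.

\subsubsection{Achievability of efficient recovery}

\begin{theorem}\label{thm:alg}
Consider a homogeneous model with $q\le n^{1-\eps}$.
\begin{enumerate}
\item Suppose that $\tmix\ge(1+\eps)\log_dn$ and $\lambda\le d^{-1/3}$. Then there is an even $\ell\le(1-\eps/2)\log_dn+2$ such that
\[
\P_=\big(\dist(1,2)\le\ell\big)\ge\delta,\qquad \P\big(\dist(1,2)\le\ell\big)\le Cn^{-\eps/2}.
\]
\item Suppose that $d\lambda^2\ge1+\eps$. Then a randomized polynomial-time test accepts with probability at least $\delta$ higher under $\P_=$ than under $\P$.
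\end{enumerate}
In both cases $\Sep_{\le C\log n}\ge\delta$.
\end{theorem}

The condition $\lambda\le d^{-1/3}$ holds everywhere below the KS bound. Part~1 says that a ball of expected size $O(n^{1-\eps/2})$ around a vertex captures, on average, a constant fraction of its community.

Asking for several disjoint paths sharpens the test. When the labels are well separated, this yields a partition in the sense of~\cite{CMSW}. Let $\mathrm{Align}(\hat\sigma,\sigma)$ be the fraction of vertices on which $\hat\sigma$ and $\sigma$ agree, maximized over permutations of the labels.

\begin{theorem}\label{thm:partition}
In the setting of Theorem~\ref{thm:alg}(1), let $\psi(x,y)=P^\ell(x,y)/P^\ell(x,x)$ and fix $k\ge1$. There is a polynomial-time test whose acceptance probability under $\P_{xy}$ lies between $c\,\psi(x,y)^k$ and $C\psi(x,y)^k$ for all $x,y$. If $\sum_y\psi(x,y)^k=O(1)$, then a polynomial-time algorithm outputs $\hat\sigma$ with $\E\,\mathrm{Align}(\hat\sigma,\sigma)=\Omega(1)$. In the symmetric model this condition holds with $k=\lceil2/\eps\rceil$.
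\end{theorem}

\subsubsection{Low-degree hardness of recovery}

Our main result is the converse. It places no further condition on $K$. In particular, $K$ may have zero entries and negative eigenvalues.

\begin{theorem}\label{thm:hard}
Consider a homogeneous model with $q\le n^{1-\eps}$. If
\[
d\lambda^2\le1\qquad\text{and}\qquad\tmix\le(1-\eps)\log_dn,
\]
then $\Sep_{\le D}\le Cn^{-\eps/4}$ for all $D\le n^{\eps/30}$.
\end{theorem}

The theorem is unconditional. Reading it as hardness for all efficient algorithms relies on the low-degree heuristic, which is standard for block models~\cite{HS,SW25} but has counterexamples elsewhere~\cite{Mao}.

\subsubsection{The phase transition}

If $\lambda>d^{-1/3}$ then $d\lambda^2>d^{1/3}>1$. So the two parts of Theorem~\ref{thm:alg} cover all cases of the following dichotomy.

\begin{corollary}\label{cor:main}
For a homogeneous model with $q\le n^{1-\eps}$, let
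\[
\mathrm{SNR}=\max\Big\{d\lambda^2,\ \frac{\tmix}{\log_dn}\Big\}.
\]
If $\mathrm{SNR}\ge1+\eps$, then $\Sep_{\le C\log n}\ge\delta$, and a polynomial-time test distinguishes $\P_=$ from $\P$ with constant advantage. If $\mathrm{SNR}\le1-\eps$, then $\Sep_{\le n^{\eps/30}}\le Cn^{-\eps/4}$.
\end{corollary}

Finding the threshold of a homogeneous model is thus reduced to computing a spectrum.
\begin{itemize}
\item \emph{The symmetric model.} Here $T(t)=(q-1)\lambda^t$. For $q=n^\chi$ the threshold is $d\lambda^{\min\{2,1/\chi\}}=1$, and the transition is sharp. Since always $T(t)\le(q-1)\lambda^t$, this is the easiest homogeneous model with given $q$ and $\lambda$.
\item \emph{Hierarchies.} Take nested partitions into $n^{\chi_1}\ll\dots\ll n^{\chi_r}$ equal blocks. With probability $p_j$, let $P$ move to a uniform label in the current block of level $j$, and with the remaining probability to a uniform label. Level $j$ contributes the eigenvalue $\Lambda_j=p_j+\dots+p_r$ with multiplicity about $n^{\chi_j}$. The threshold is $\max_jd\Lambda_j^{\min\{2,1/\chi_j\}}=1$.
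\item \emph{Overlapping communities.} Let a label consist of two attributes with $n^{0.49}$ values each. Let $P$ keep each attribute independently with probability $\lambda$ and resample it otherwise. There are $n^{0.98}$ communities, yet the threshold is the KS bound.
\end{itemize}

\subsubsection{Block models without symmetry}

In homogeneous models the KS bound is the threshold whenever $q\le n^{1/2-\eps}$. In general models it fails earlier, even though all communities have the same expected size and degree.

\begin{theorem}\label{thm:general}
\begin{enumerate}
\item Fix $\eta>0$ and let $K\ge\eta$ be arbitrary. If $q\le n^{(1-\eps)/3}$ and $d\lambda^2\le1$, then $\Sep_{\le D}\le Cn^{-\eps/4}$ for all $D\le n^{\eps/30}$.
\item For each $\eps<1/10$ there are a constant $d$ and models with $q\le n^{1/3+\eps}$, $K\ge1/4$ and $d\lambda^2\le(11/12)^2$ that have the following property. For some label $o$, a polynomial-time test accepts with probability at least $\delta$ under every $\P_{oy}$, and with probability at most $3n^{-\eps}$ under $\P$.
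\end{enumerate}
\end{theorem}

The models in part~2 have $\tmix\le\frac23\log_dn+2$, so the mixing criterion does not govern inhomogeneous models.

\subsection{Proof techniques}

The expectation of a subgraph statistic is an average of products of powers of $K-1$, one for each long path in the subgraph. Our main tool is a H\"older inequality for these averages (Proposition~\ref{prop:holder}). It bounds them by Schatten norms, with exponents given by the edge marginals of any random spanning forest. Homogeneity enters because the partial sums over a subtree have the same norm at every label. The inequality converts a statement about an arbitrary graph into one about the function $T$.

For the lower bound we use the duality method of Sohn and Wein~\cite{SW25}. We write their recursive certificate in closed form, as the M\"obius transform of a conditional expectation given a subgraph. The difficulty is that this conditional expectation is a ratio of partition functions, and with many communities its denominator can be polynomially large. A convex program over random spanning trees splits each subgraph into two parts. The first may be strongly correlated, but it is rare enough that the trivial bound suffices. Relative to the first part, the second is weakly correlated. There the denominator has no zeros in a large polydisc, and Cauchy's estimate gives the required decay.

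The algorithms are analyzed by second moments. Above the KS bound we use self-avoiding walks and color coding, as Hopkins and Steurer~\cite{HS} did for fixed $q$.

\subsection{Discussion and future directions}

The closest works are~\cite{CMSW,CGV1}. For the symmetric model, \cite{CGV1} already observed that a subgraph count has two competing variance terms, and \cite{CGV1,CGV2} used motifs attached to two vertices. The threshold of~\cite{CMSW} is an instance of the log-density threshold of~\cite{BCCFV}. Graph distances were used for community detection in~\cite{BB14,AS15}. Group-invariant kernels and spectral criteria have been studied for the different problem of detecting latent structure~\cite{BB,MWX}.

Our results have two limitations. For general homogeneous models we test pairs. We construct a partition only under the separation condition of Theorem~\ref{thm:partition}, and its guarantee is in expectation. Also, the test in Theorem~\ref{thm:general}(2) concerns one community, and we do not show that a constant fraction of the labels can be recovered there.

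We have not optimized the exponent $\eps/30$. The proof suggests the following answer.

\begin{question}
In a homogeneous model below the KS bound with $q\le d^{\tmix}\le n$, is the least degree at which $\Sep_{\le D}$ is bounded below equal to $n^{1+o(1)}/d^{\tmix}$?
\end{question}

\subsection{An intuition for the mixing time}

This heuristic is not used in the proofs. Two typical vertices are joined by about $d^\ell/n$ paths of length $\ell$. For two vertices in the same community and even $\ell$, the mean is larger by the factor $1+T(\ell)$. Poisson variables with these means can be distinguished when
\[
\frac{d^\ell}{n}\min\{T(\ell),T(\ell)^2\}\gtrsim1 .
\]
For $\ell\le\tmix$ the left side is log-convex in $\ell$. So it is largest at one of the two ends, where it is about $q/n$ or $d^{\tmix}/n$. For $\ell\ge\tmix$ it eventually grows if $d\lambda^2>1$, and otherwise it never increases. Theorem~\ref{thm:hard} shows that no other subgraph does substantially better than a path.

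\subsection*{Organization}
Section~\ref{sec:alg} proves the H\"older inequality and Theorems~\ref{thm:alg} and~\ref{thm:partition}. Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and Section~\ref{sec:general} proves Theorem~\ref{thm:general}.

\section{Achievability of efficient recovery}\label{sec:alg}

\subsection{Preliminaries and a H\"older inequality}

We view a matrix $F$ as the operator $h\mapsto\frac1q\sum_yF(\cdot,y)h(y)$ on $L^2([q])$ with the uniform measure. Powers of $K$ and of $J=K-1$ are operator powers. Thus $K^\ell=qP^\ell=1+J^\ell$, and $J=\sum_{i\ge2}\lambda_i\,\phi_i\otimes\phi_i$ with real orthonormal $\phi_i$. By H\"older's inequality,
\begin{equation}\label{eq:logconvex}
T(b)\le q^{1-b/t}\,T(t)^{b/t}\qquad(0<b\le t),
\end{equation}
and the same holds with $1+T$ in place of $T$.

For a complex function $g$ with $g(0)=0$, put $g(J)=\sum_{i\ge2}g(\lambda_i)\,\phi_i\otimes\phi_i$. This is a polynomial in $J$, so it is invariant under all symmetries. In a homogeneous model its diagonal is therefore constant, which gives
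\begin{equation}\label{eq:diag}
\sum_{i\ge2}|g(\lambda_i)|\,\phi_i(x)^2=\sum_{i\ge2}|g(\lambda_i)|\qquad\text{for every }x .
\end{equation}
In particular $|J^b(x,y)|\le T(b)$, and $J^b(x,x)=T(b)$ for even $b$. In a homogeneous model $\P_{xy}$ is also unchanged if we replace $(x,y)$ by its image under a uniformly random symmetry.

\begin{proposition}\label{prop:holder}
Let the model be homogeneous. Let $S$ be a finite multigraph, with loops allowed and with edge lengths $\ell_e\in\{1,2,\dots\}$, whose vertices are partitioned into blocks. Give the vertices random labels so that the blocks are independent and the joint law within each block is invariant under all symmetries. Let $R\subseteq S$ be a random edge set that is a forest after each block is contracted, and put $\theta_e=\Pr(e\notin R)$. Then
\[
\Big|\E\prod_{e=uv\in S}J^{\ell_e}(\sigma_u,\sigma_v)\Big|\le\prod_{e\in S}T(\ell_e/\theta_e)^{\theta_e},
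\]
where a factor with $\theta_e=0$ means $\lambda^{\ell_e}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed forest.} Let $R$ be deterministic and let $F_e=g_e(J)$. We claim that
\begin{equation}\label{eq:forest}
\Big|\E\prod_{e=uv}F_e(\sigma_u,\sigma_v)\Big|\le\prod_{e\in R}\max_i|g_e(\lambda_i)|\ \prod_{e\notin R}\sum_i|g_e(\lambda_i)|.
\end{equation}
We use a generalized Cauchy--Schwarz inequality (compare~\cite{Fin,Lov}).
\begin{itemize}
\item[$(*)$] Take functions of independent variables, with each variable occurring in at most two of them. Multiply them and average over the variables that occur twice. The $L^2$ norm of the result is at most the product of their $L^2$ norms.
\end{itemize}
For two functions this is submultiplicativity of the Frobenius norm, and the general case follows by induction.

For $e\notin R$, choose a square root of $g_e$ and let $\xi_e=\sqrt{g_e}(J)$. Then $F_e(x,y)$ is the average of $\xi_e(x,\omega_e)\xi_e(y,\omega_e)$ over a new uniform label $\omega_e$. Attach these two factors to the blocks containing the respective ends of $e$. By~\eqref{eq:diag}, each has $L^2(\omega_e)$ norm $(\sum_i|g_e(\lambda_i)|)^{1/2}$, whatever the label of its end.

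Root each tree of the contracted forest. For a block $I$, let $v_I$ be the end in $I$ of its parent edge, or any vertex of $I$ if $I$ is a root. Multiply all factors attached to $I$ and its descendants, together with $F_e$ for the edges of $R$ among these blocks. Condition on $\sigma_{v_I}=x$ and on the variables $\omega_e$ that occur only once in this product, and call the expectation $m_I(x,\omega)$. If $I$ has parent edge $e$, put
\[
\tilde m_I(x,\omega)=\frac1q\sum_yF_e(x,y)\,m_I(y,\omega).
\]
Both functions are unchanged when one symmetry is applied to all their arguments. By transitivity, their $L^2(\omega)$ norms do not depend on $x$. These norms therefore equal the $L^2(x,\omega)$ norms, and so
\[
\|\tilde m_I\|\le\max_i|g_e(\lambda_i)|\cdot\|m_I\| .
\]

The blocks are independent and each label is uniform. Hence $m_I$ is an average, over the labels in $I$, of the product of the functions $\tilde m_{I'}$ of its children and the factors $\xi_e$ attached to $I$. By $(*)$ and the triangle inequality, $\|m_I\|$ is at most the product of their norms. Induction up each tree, followed by one more use of $(*)$ for the roots, proves~\eqref{eq:forest}.

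\emph{Step 2: interpolation.} For $\zeta\in\mathbb C^S$, let $H(\zeta)$ be the expectation in~\eqref{eq:forest} with $g_e(t)=\mathrm{sgn}(t)^{\ell_e}|t|^{\zeta_e}$ for $t\ne0$. It is a finite sum of exponentials, and we wish to bound $|H((\ell_e)_e)|$. By the three-lines theorem, $\mathcal M(a)=\sup_{b\in\mathbb R^S}|H(a+\mathrm ib)|$ is log-convex on $\mathbb R^S$.

Let $a_e(R)=(\ell_e/\theta_e)\one\{e\notin R\}$ if $\theta_e>0$, and $a_e(R)=\ell_e$ if $\theta_e=0$. The mean of $a(R)$ is $(\ell_e)_e$. By~\eqref{eq:forest},
\[
\mathcal M(a(R))\le\prod_{e:\,\theta_e=0}\lambda^{\ell_e}\ \prod_{e\notin R}T(\ell_e/\theta_e).
\]
Taking the geometric mean over $R$ completes the proof.
\end{proof}

\subsection{Path counting}

Let $\mathcal P$ be the set of self-avoiding paths of length $\ell\ge2$ from $1$ to $2$ in the complete graph. A \emph{$k$-bundle} is a $k$-tuple of paths in $\mathcal P$ with disjoint interiors, and we identify it with its union.

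Given a bundle $H$ and $\gamma\in\mathcal P$, an \emph{ear} is a nontrivial subpath of $\gamma$ that has both ends in $H$, but no edge or interior vertex in $H$. The $r=r(\gamma)$ ears are separated by $r+1$ \emph{runs}. Each run is a subpath, possibly a single vertex, of one of the $k$ paths of $H$. Let $a=a(\gamma)$ be the total length of the runs. Exactly $k$ paths have $r=0$.

\begin{lemma}\label{lem:ears}
Fix $k$ and $\kappa>1$, and suppose $\ell=O(\log n)$ and $q\le n^{1-\eps}$. For every $k$-bundle $H$,
\[
\sum_{\gamma\in\mathcal P:\,r\ge1}n^{-(\ell-a-r)}\Big(\frac{2q}n\Big)^{r-1}\kappa^{-a}\le C .
\]
\end{lemma}

\begin{proof}
The first and last runs are each determined by a length and one of $k$ paths. Each of the other $r-1$ runs is determined by its ends, which gives at most $(k\ell)^2$ choices. There are then at most $\ell^{r-1}$ choices for the lengths of the ears, and at most $n^{\ell-a-r}$ for their interior vertices. So the sum is at most
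\[
\Big(k\sum_{j\ge0}\kappa^{-j}\Big)^2\sum_{r\ge1}\Big(\frac{2k^2\ell^3q}{n}\Big)^{r-1}\le C.\qedhere
\]
\end{proof}

The next lemma does not need homogeneity. Let $N_k$ be the number of $k$-bundles in $G$.

\begin{lemma}\label{lem:bundles}
In the setting of Lemma~\ref{lem:ears}, suppose that $K^b\le q\rho^b$ for $1\le b\le\ell$, where $d\rho\ge\kappa$. Put $\mu=q(d\rho)^\ell/n$. Then
\[
\E_{xy}N_k=(1-o(1))\Big(\frac{d^\ell}nK^\ell(x,y)\Big)^k,\qquad\E_{xy}N_k^2\le C(1+\mu)^k\,\E_{xy}N_k .
\]
\end{lemma}

\begin{proof}
The first formula follows by averaging over the interior labels. For the second, condition on a bundle $H$ being present and on the labels of its vertices. The other labels remain independent and uniform. The paths of a second bundle $(\gamma_1,\dots,\gamma_k)$ have disjoint interiors, so its conditional probability is the product over all their ears of $(d/n)^bK^b(\cdot,\cdot)$, where $b$ is the length of the ear. This is at most $\prod_i\pi(\gamma_i)$, where
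\begin{equation}\label{eq:pi}
\pi(\gamma)=\Big(\frac dn\Big)^{\ell-a}q^r\rho^{\ell-a}=\mu\,n^{-(\ell-a-r)}\Big(\frac qn\Big)^{r-1}(d\rho)^{-a}.
\end{equation}
Paths with $r=0$ have $\pi(\gamma)=1$, so Lemma~\ref{lem:ears} gives $\sum_\gamma\pi(\gamma)\le k+C\mu$.
\end{proof}

\subsection{Below the KS threshold -- Theorems~\ref{thm:alg}(1) and~\ref{thm:partition}}

\begin{proof}[Proof of Theorem~\ref{thm:alg}(1)]
Let $t_0=(1+\eps)\log_dn$, so that $T(t_0)\ge1$. Put $\mu_t=d^t(1+T(t))/n$. For $t\le t_0$ we have $T(t)\ge\lambda^{t-t_0}\ge d^{(t_0-t)/3}$. Hence $\mu_t\ge1$ whenever $(1-\eps/2)\log_dn\le t\le t_0$.

Let $\ell$ be the least positive even integer with $\mu_\ell\ge1$. Then $\ell\le(1-\eps/2)\log_dn+2$. Also $\ell\ge\eps\log_dn$, because $\mu_t\le d^tq/n$. Since $T$ is nonincreasing, minimality gives $1\le\mu_\ell\le d^2$.

Define $\rho$ by $q\rho^\ell=1+T(\ell)$. By~\eqref{eq:logconvex}, $K^b\le1+T(b)\le q\rho^b$ for $b\le\ell$. Moreover $(d\rho)^\ell=\mu_\ell\,n/q\ge n^\eps$, so $d\rho\ge d^\eps$. Lemma~\ref{lem:bundles} applies with $\mu=\mu_\ell$, and gives
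\[
\E_{xy}N_k=(1-o(1))(\mu_\ell\,\psi(x,y))^k,\qquad\E_{xy}N_k^2\le C\,\E_{xy}N_k .
\]
By the first and second moment methods,
\begin{equation}\label{eq:accept}
c\,\psi(x,y)^k\le\P_{xy}(N_k>0)\le C\,\psi(x,y)^k .
\end{equation}
With $k=1$ and $x=y$ this gives $\P_=(\dist(1,2)\le\ell)\ge\delta$. Counting paths gives $\P(\dist(1,2)\le\ell)\le\sum_{j\le\ell}d^j/n\le Cn^{-\eps/2}$.

Finally, $N_1$ is a polynomial of degree $\ell$. Its mean is at least $1-o(1)$ under $\P_=$ and is $o(1)$ under $\P$, and both second moments are bounded. Hence $\Sep_{\le\ell}\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
Accept a pair of vertices if they are joined by a $k$-bundle. Color coding~\cite{AYZ} finds, in polynomial time, a copy of any graph of bounded treewidth on $O(\log n)$ vertices, and one may prescribe the images of two vertices. So the first claim is~\eqref{eq:accept}.

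Suppose $\sum_y\psi(x,y)^k=O(1)$. Note that $q\ge\lambda^{-t_0}\to\infty$. For a vertex $v$, let $\mathcal A_v$ be the set of vertices accepted with $v$, and let $\mathcal C_v$ be the community of $v$. By~\eqref{eq:accept},
\[
\E|\mathcal A_v|\le Cn/q,\qquad\E|\mathcal A_v\cap\mathcal C_v|\ge cn/q .
\]
Also $|\mathcal C_v|\le2n/q$, except with probability $\exp(-n^{\Omega(1)})$. Markov's inequality and its reverse give constants $c_1,C_1$ such that, with probability at least $c_1$,
\[
|\mathcal A_v\cap\mathcal C_v|\ge c_1n/q\qquad\text{and}\qquad|\mathcal A_v\cup\mathcal C_v|\le C_1n/q .
\]

Draw $q$ independent uniform vertices as pivots. Let $\hat\sigma_v$ be the index of the first pivot in $\mathcal A_v$, or $1$ if there is none. On the event above, with probability at least $c_1(1-C_1/q)^{q-1}=\Omega(1)$, one pivot lies in $\mathcal A_v\cap\mathcal C_v$ and no other lies in $\mathcal A_v\cup\mathcal C_v$. Send the index of each pivot that is alone in its community to that community. This map is injective, so it extends to a permutation, under which $v$ is labeled correctly with constant probability.

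In the symmetric model, $K^\ell(x,y)\le1$ for $x\ne y$. Hence $\psi(x,y)\le1/(1+T(\ell))\le d^\ell/n\le Cn^{-\eps/2}$, and $k=\lceil2/\eps\rceil$ suffices.
\end{proof}

\subsection{Above the KS threshold -- Theorem~\ref{thm:alg}(2)}

Let $\ell$ be the least even integer that is at least $2\log n/\log(1+\eps)$. Define $\rho$ by $q\rho^\ell=T(\ell)$, and put $\mu=d^\ell T(\ell)/n$. By~\eqref{eq:logconvex}, $T(b)\le q\rho^b$ for $b\le\ell$. Since $T(\ell)\ge\lambda^\ell$,
\[
d\rho\lambda\ge d\lambda^2q^{-1/\ell}\ge\sqrt{1+\eps}.
\]
Let $X_\gamma=\prod_{e\in\gamma}(Y_e-d/n)$ and $X=\sum_{\gamma\in\mathcal P}X_\gamma$. Then $\E_=X=(1-o(1))\mu$ and $\E X=0$. We claim that under both laws,
\begin{equation}\label{eq:second}
\sum_{\gamma,\gamma'\in\mathcal P}|\E X_\gamma X_{\gamma'}|\le C\mu^2 .
\end{equation}
This implies $\Sep_{\le\ell}\ge\delta$.

Given the labels, $Y_{uv}-d/n$ has mean $\frac dnJ(\sigma_u,\sigma_v)$ and second moment $\frac dn(c_0+c_1J(\sigma_u,\sigma_v))$, where $c_0=1-d/n$ and $c_1=1-2d/n$. So the terms with $\gamma=\gamma'$ contribute at most
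\[
\frac{d^\ell}n(1+T(\ell))\le\frac{2n}{(d\lambda^2)^\ell}\,\mu^2\le\mu^2 .
\]

Now let $\gamma'$ have $r\ge1$ ears with respect to $\gamma$, of lengths $b_1,\dots,b_r$. Cut $\gamma$ into pieces at the ends of the ears. Each run of positive length is one piece. Average over the labels interior to the ears and pieces. Apart from an overall factor $(d/n)^{2\ell-a}$, an ear or an unshared piece of length $b$ contributes $J^b$, and a run of length $b$ contributes $c_0^b+c_1^bJ^b$. Expanding gives at most $2^{r+1}$ terms.

We bound each term by Proposition~\ref{prop:holder}, with $\{1,2\}$ as one block and all other blocks singletons. The ears are never in $R$, so they contribute $\prod_jT(b_j)\le q^r\rho^{\ell-a}$. There are two cases for the pieces.
\begin{itemize}
\item If no run was replaced by a constant, the pieces form a cycle after contraction. Let $R$ omit one piece, chosen with probability proportional to its length. The pieces contribute $T(\ell)$.
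\item Otherwise the remaining pieces form a forest, which we take as $R$. They contribute at most $\lambda^{\ell-a}$.
\end{itemize}
Both bounds are at most $T(\ell)\lambda^{-a}$. As in~\eqref{eq:pi}, we obtain
\[
|\E X_\gamma X_{\gamma'}|\le4\mu^2\,n^{-(\ell-1)}\cdot n^{-(\ell-a-r)}\Big(\frac{2q}n\Big)^{r-1}(d\rho\lambda)^{-a}.
\]
Lemma~\ref{lem:ears} and $|\mathcal P|\le n^{\ell-1}$ now give~\eqref{eq:second}.

To obtain an algorithm, color the vertices other than $1,2$ at random with $\ell-1$ colors. The interior of a path receives distinct colors with a probability $p\ge e^{-\ell}$. Dynamic programming computes the sum of $X_\gamma$ over such paths in time $2^\ell n^{O(1)}$. Average this sum over $\lceil1/p\rceil$ independent colorings and divide by $p$. The result $\tilde X$ has the same mean as $X$. Its second moment is a combination of the terms $\E X_\gamma X_{\gamma'}$ with coefficients in $[0,2]$, so it is $O(\mu^2)$.

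Truncating $\tilde X/\mu$ to $[-M,M]$ changes its means by $O(1/M)$. Fix a large $M$, and accept with probability $1/2$ plus the truncated value divided by $2M$. This test has constant advantage. \qed

\section{Low-degree hardness}\label{sec:hard}

Sections~\ref{sec:cert} and~\ref{sec:skeleton} apply to every $K$. We assume $q\le n^{1-\eps}$ and $1\le D\le n^{\eps/30}$.

\subsection{The certificate}\label{sec:cert}

Fix labels $x,y$, and let $z$ be a uniform sign. If $z=1$, set $(\sigma_1,\sigma_2)=(x,y)$. In the homogeneous case, apply a uniformly random symmetry to this pair. If $z=-1$, draw $\sigma_1,\sigma_2$ independently and uniformly. Draw the other labels and the graph as usual, and write $\Eb$ for the expectation. Then
\[
\E_{xy}f-\E f=2\,\Eb[zf],\qquad\E_{xy}f^2+\E f^2=2\,\Eb f^2 .
\]
For edge sets $\alpha,\beta$ in the complete graph, define
\[
Z(\alpha)=\Eb\prod_{uv\in\alpha}K(\sigma_u,\sigma_v),\qquad
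\Phi(\alpha)=\Eb[z\mid\alpha\subseteq G],\qquad
w(\beta)=\sum_{\alpha\subseteq\beta}(-1)^{|\beta\setminus\alpha|}\Phi(\alpha).
\]
We set $\Phi(\alpha)=0$ if $Z(\alpha)=0$. Note that $|\Phi|\le1$, and that $Z(\beta)>0$ implies $Z(\alpha)>0$ for all $\alpha\subseteq\beta$.

\begin{lemma}\label{lem:cert}
Every $f$ of degree at most $D$ satisfies
\[
(\E_{xy}f-\E f)^2\le4\,(\E_{xy}f^2+\E f^2)\sum_{|\beta|\le D}\Big(\frac dn\Big)^{|\beta|}w(\beta)^2Z(\beta).
\]
\end{lemma}

\begin{proof}
Let $p_{uv}=\frac dnK(\sigma_u,\sigma_v)\le dq/n$, and put
\[
U=\sum_{|\beta|\le D}w(\beta)\prod_{e\in\beta}\frac{Y_e-p_e}{1-p_e}.
\]
Given the labels and $z$, the product indexed by $\beta$ has inner product $\one\{\beta\subseteq\alpha\}\prod_{e\in\alpha}p_e$ with $Y^\alpha=\prod_{e\in\alpha}Y_e$. For $|\alpha|\le D$, M\"obius inversion gives
\[
\Eb[UY^\alpha]=\Eb[Y^\alpha]\sum_{\beta\subseteq\alpha}w(\beta)=\Eb[Y^\alpha]\,\Phi(\alpha)=\Eb[zY^\alpha].
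\]
Hence $\Eb[zf]^2=\Eb[Uf]^2\le\Eb U^2\cdot\Eb f^2$. The products in $U$ are orthogonal given the labels, so
\[
\Eb U^2=\sum_{|\beta|\le D}w(\beta)^2\,\Eb\prod_{e\in\beta}\frac{p_e}{1-p_e}.
\]
Finally, $(1-dq/n)^{-D}\le2$.
\end{proof}

\subsection{Removing the uninformative terms}\label{sec:skeleton}

Assume $Z(\beta)>0$. Deleting a pendant edge whose leaf is not $1$ or $2$ leaves $\Phi$ unchanged, since the rows of $K$ average to $1$. So does deleting any edge from a component that contains neither $1$ nor $2$. If $\beta$ has an edge of either kind, the terms of $w(\beta)$ cancel in pairs. Also $w(\emptyset)=0$.

It therefore suffices to consider \emph{informative} $\beta$. These are nonempty, have $Z(\beta)>0$, have $1$ or $2$ in every component, and have degree at least two at all their other vertices.

Call $1$, $2$ and the vertices of degree at least three \emph{branch vertices}. They cut $\beta$ into paths, possibly closed, which we call \emph{segments}. The segments are the edges of a multigraph $M$ on the branch vertices. Let $m=|M|$, and let $\ell_e$ be the length of the segment $e$. Let $M^\circ$ be the connected multigraph obtained by identifying $1$ and $2$, and let $\Delta$ be its cycle rank.

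If there are $k$ branch vertices besides $1,2$, then $m=k+\Delta$ and $2m\ge3k$. Consequently
\[
1\le\Delta\le m\le\min\{3\Delta,D\},\qquad k\le2\Delta,
\]
and $\beta$ has $|\beta|-\Delta$ vertices other than $1,2$.

We identify a set $S\subseteq M$ with the union of its segments. For a segment $e$ with ends $u,v$, write $J_e=J^{\ell_e}(\sigma_u,\sigma_v)$. Then $Z(S)=\Eb\prod_{e\in S}(1+J_e)$. An incomplete segment can be removed by deleting pendant edges, and the signs of the proper subsets of a segment sum to $-1$. Hence
\begin{equation}\label{eq:w}
w(\beta)=\sum_{S\subseteq M}(-1)^{|M\setminus S|}\Phi(S).
\end{equation}

\begin{lemma}\label{lem:count}
Suppose that for all $x,y$, every informative $\beta$ with $|\beta|\le D$ satisfies
\begin{equation}\label{eq:goal}
d^{|\beta|}\,w(\beta)^2Z(\beta)\le(CD^6n^{1-\eps})^\Delta .
\end{equation}
Then $\Sep_{\le D}\le C'n^{-\eps/4}$.
\end{lemma}

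\begin{proof}
Given $\Delta$, the shape of $\beta$ is specified by $k$ and by the ends and length of each segment. This gives at most $(2\Delta+1)\big((2\Delta+2)^2D\big)^{3\Delta}\le(CD^9)^\Delta$ shapes. Each shape has at most $n^{|\beta|-\Delta}$ embeddings. So the sum in Lemma~\ref{lem:cert} is at most $\sum_{\Delta\ge1}(CD^{15}n^{-\eps})^\Delta=O(n^{-\eps/2})$.
\end{proof}

\subsection{Choosing the spanning tree}

Assume now the hypotheses of Theorem~\ref{thm:hard}, and put $L=(1-\eps)\log_dn$. Thus
\[
q\le d^L=n^{1-\eps},\qquad T(L)\le1,\qquad\lambda\le d^{-1/2}.
\]
For $t\ge L$ we have $T(t)\le\lambda^{t-L}\le d^{-(t-L)/2}$. For $t\le L$, \eqref{eq:logconvex} gives $T(t)\le d^{L-t}$. Hence, for $\theta\in[0,1]$,
\begin{equation}\label{eq:tau}
T(\ell/\theta)^\theta\le\tau(\ell-\theta L),\qquad\text{where}\quad
\tau(s)=\begin{cases}d^{-s/2},&s\ge0,\\ d^{-s},&s<0.\end{cases}
\end{equation}

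Fix an informative $\beta$. For a random spanning tree $R$ of $M^\circ$, let $\theta_e=\Pr(e\notin R)$ and $s_e=\ell_e-\theta_eL$. Every spanning tree omits $\Delta$ edges, so
\begin{equation}\label{eq:sum}
\sum_{e\in M}s_e=|\beta|-L\Delta .
\end{equation}
Define $h$ by $d^h=64m^2$. Choose the law of $R$ to minimize $\sum_e(h-s_e)_+^2$, and put
\[
A=\{e:s_e<h\},\qquad B=M\setminus A .
\]

\begin{lemma}\label{lem:tree}
Almost surely, $R\cap B$ is a forest after each component of $A$ in $M^\circ$ is contracted.
\end{lemma}

\begin{proof}
Let $R$ have positive probability. Suppose that some $e\in A\setminus R$ closes a cycle in $R$ that contains an edge $e'\in B$. Move a small mass $t$ from $R$ to $R+e-e'$. This raises $s_e$ and lowers $s_{e'}$, each by $Lt$. The term of $e$ in the objective decreases at first order in $t$, while the term of $e'$ increases by at most $(Lt)^2$. This contradicts minimality.

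Hence $R\cap A$ spans every component of $A$. Contracting these components therefore amounts to contracting edges of the tree $R$, which leaves a tree.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

We verify~\eqref{eq:goal} by bounding $Z(\beta)$ and $w(\beta)$ separately.

\emph{The partition function.} Expand $Z(\beta)=\sum_{S\subseteq M}\Eb\prod_{e\in S}J_e$. Apply Proposition~\ref{prop:holder} to each term, with the forest $R\cap S$, the block $\{1,2\}$, and all other blocks singletons. By~\eqref{eq:tau},
\begin{equation}\label{eq:Z}
Z(\beta)\le\prod_{e\in M}(1+\tau(s_e))\le2^m\prod_{e\in A}d^{(-s_e)_+}.
\end{equation}

\emph{The coefficient.} Fix $A'\subseteq A$. Let $\langle\cdot\rangle$ be the expectation of $(z,\sigma)$ under the probability measure with density $\prod_{e\in A'}(1+J_e)/Z(A')$. Take as blocks the components of $A$ in $M^\circ$, including isolated vertices, so that $1$ and $2$ lie in one block. Given $z$, the density factorizes over the blocks, and each factor is invariant under symmetries. For $S\subseteq B$, Lemma~\ref{lem:tree} allows us to apply Proposition~\ref{prop:holder} given $z$, with the forest $R\cap S$. It gives
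\begin{equation}\label{eq:weak}
\Big|\Big\langle\prod_{e\in S}J_e\Big\rangle\Big|,\ \Big|\Big\langle z\prod_{e\in S}J_e\Big\rangle\Big|\le\prod_{e\in S}d^{-s_e/2}.
\end{equation}

For $t\in\mathbb C^B$, define
\[
Q(t)=\Big\langle\prod_{e\in B}(1+t_eJ_e)\Big\rangle,\qquad N(t)=\Big\langle z\prod_{e\in B}(1+t_eJ_e)\Big\rangle .
\]
At the indicator vector of $S\subseteq B$, the ratio $N/Q$ equals $\Phi(A'\cup S)$. Let $r_e=d^{s_e/2}/(4m)$, which is at least $2$ for $e\in B$. On the polydisc $|t_e|\le r_e$, \eqref{eq:weak} gives
\[
|Q-1|\le e^{1/4}-1,\qquad|N|\le e^{1/4}.
\]
So $N/Q$ is analytic there and bounded by $2$. This polydisc contains the polydisc of radii $r_e/2$ around each point of $[0,1]^B$. By Cauchy's estimate,
\[
\Big|\sum_{S\subseteq B}(-1)^{|B\setminus S|}\Phi(A'\cup S)\Big|
=\Big|\int_{[0,1]^B}\Big(\prod_{e\in B}\frac{\partial}{\partial t_e}\Big)\frac NQ\,\mathrm dt\Big|
\le2\prod_{e\in B}8m\,d^{-s_e/2}.
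\]
Summing over $A'\subseteq A$ in~\eqref{eq:w} yields
\begin{equation}\label{eq:wbound}
w(\beta)^2\le4^{m+1}\prod_{e\in B}64m^2d^{-s_e}.
\end{equation}

\emph{Conclusion.} By~\eqref{eq:sum}, $d^{|\beta|}=d^{L\Delta}\prod_ed^{s_e}$. Multiply this by~\eqref{eq:Z} and~\eqref{eq:wbound}. Each segment in $B$ contributes $64m^2$. Each segment in $A$ contributes $d^{(s_e)_+}\le d^h=64m^2$. Therefore
\[
d^{|\beta|}\,w(\beta)^2Z(\beta)\le4\,(512m^2)^m\,d^{L\Delta}\le(CD^6n^{1-\eps})^\Delta ,
\]
since $m\le\min\{3\Delta,D\}$. Lemma~\ref{lem:count} completes the proof. \qed

\section{Block models without symmetry}\label{sec:general}

\subsection{Hardness below $n^{1/3}$ communities -- Theorem~\ref{thm:general}(1)}

Without homogeneity, the norms in the proof of Proposition~\ref{prop:holder} depend on the label. This costs a factor $\sqrt q$ for each leaf of the tree.

\begin{lemma}\label{lem:pinned}
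Let $S$ be a multigraph with edge lengths $\ell_e$. Fix the labels of a nonempty set of its vertices, and let the other labels be independent and uniform. Suppose that $S$ is connected, with cycle rank $\Delta$, after the fixed vertices are contracted to a root. Then
\[
\Big|\E\prod_{e=uv\in S}J^{\ell_e}(\sigma_u,\sigma_v)\Big|\le q^{3\Delta/2}\prod_{e\in S}\lambda^{\ell_e}.
\]
\end{lemma}

\begin{proof}
If a vertex that is not fixed has degree one, the expectation is zero. Otherwise let $R$ be a depth-first search tree from the root. Every leaf of $R$ meets an edge outside $R$, and no such edge joins two distinct leaves. So $R$ has at most $\Delta$ leaves, not counting the root.

Define $\xi_e$, $m_v$ and $\tilde m_v$ as in Step~1 of Proposition~\ref{prop:holder}, with $F_e=J^{\ell_e}$. Since $\sum_i\phi_i(x)^2\le q$, each factor $\xi_e$ has $L^2(\omega_e)$ norm at most $(q\lambda^{\ell_e})^{1/2}$ at every label. Let $a_v(x)$ and $\tilde a_v(x)$ be the $L^2(\omega)$ norms of $m_v(x,\cdot)$ and $\tilde m_v(x,\cdot)$. If $e$ is the parent edge of $v$, then
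\[
\|\tilde a_v\|_2\le\lambda^{\ell_e}\|a_v\|_2,\qquad\|\tilde a_v\|_\infty\le\sqrt q\,\|\tilde a_v\|_2 .
\]
By $(*)$, $a_v(x)$ is at most the product of $\tilde a_{v'}(x)$ over the children $v'$ of $v$, times the norms of the factors $\xi_e$ at $v$. Use the $L^2$ norm for one child of each non-root vertex, and the supremum norm for all other children, including all children of the root. The number of supremum norms used equals the number of leaves. So the edges of $R$ cost at most $q^{\Delta/2}\prod_{e\in R}\lambda^{\ell_e}$, and the other edges cost $q^\Delta\prod_{e\notin R}\lambda^{\ell_e}$.
\end{proof}

Fix an informative $\beta$. Call $S\subseteq M$ \emph{rooted} if each of its components contains $1$ or $2$. For such $S$, let $\Delta(S)$ be its cycle rank in $M^\circ$, and put
\[
\Lambda(S)=q^{3\Delta(S)/2}\prod_{e\in S}\lambda^{\ell_e},\qquad u(S)=Z(S)\,w(S).
\]
We have $u(S)=0$ if $S$ is empty or not rooted.

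The definitions and~\eqref{eq:w} give $\Eb[z\prod_{e\in S}(1+J_e)]=Z(S)\sum_{S'\subseteq S}w(S')$. Taking the M\"obius transform of both sides,
\[
\Eb\Big[z\prod_{e\in S}J_e\Big]=\sum_{S'\subseteq S}u(S')\,\Big\langle\prod_{e\in S\setminus S'}J_e\Big\rangle_{S'},
\]
where $\langle\cdot\rangle_{S'}$ has density $\prod_{e\in S'}(1+J_e)/Z(S')$. Let $S'\subseteq S$ both be rooted. Condition on the labels of $1$, $2$ and the vertices of $S'$. Contracting these vertices in $S\setminus S'$ leaves cycle rank $\Delta(S)-\Delta(S')$. So Lemma~\ref{lem:pinned} bounds the bracket by $q^{3(\Delta(S)-\Delta(S'))/2}\prod_{e\in S\setminus S'}\lambda^{\ell_e}$. It also bounds the left side by $\Lambda(S)$.

As in~\cite{SW25}, induction now gives $|u(S)|\le b_{|S|}\Lambda(S)$, where $b_j=1+\sum_{i=1}^{j-1}\binom jib_i$. The number $b_j$ counts ordered partitions of a $j$-element set, so $b_j\le j^j$.

Since $K^\ell\ge\eta$ for all $\ell\ge1$, we have $Z(\beta)\ge\eta^m$. Using $d\lambda^2\le1$,
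\[
d^{|\beta|}\,w(\beta)^2Z(\beta)=\frac{d^{|\beta|}u(M)^2}{Z(\beta)}\le\Big(\frac{m^2}\eta\Big)^mq^{3\Delta}\le(CD^6n^{1-\eps})^\Delta .
\]
Lemma~\ref{lem:count} completes the proof. \qed

\subsection{Crossing the KS bound -- Theorem~\ref{thm:general}(2)}

The idea is that short cycles concentrate in a small set of communities, and that walks from one special community are steered into this set.

\emph{The model.} Fix an integer $d$ with $d^\eps\ge2048^2$. Put
\[
q=\lfloor n^{1/3+\eps}\rfloor,\qquad t=\Big\lfloor\frac{1-\eps}3\log_dn\Big\rfloor .
\]
Arrange at most $2d^t$ of the labels as a complete $d$-ary tree of depth $t$ with root $o$. Let $W(x,y)=1/(3d)$ if $xy$ is an edge of the tree, let $W(x,x)=1/(4\sqrt d)$ if $x$ is a leaf, and let $W$ vanish elsewhere. With $g(x)=1-\sum_yW(x,y)\in[1/2,1]$, define
\[
P=W+\frac{gg^\top}{\sum_xg(x)},\qquad K=qP .
\]
Then $P$ is symmetric and stochastic, $K\ge1/4$, and $K\ge qW$.

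The adjacency matrix of the tree has norm at most $2\sqrt d$, so $\|W\|\le11/(12\sqrt d)$. Interlacing gives $\lambda\le\|W\|$, and hence $d\lambda^2\le(11/12)^2$. Since $P$ has rank at most $2d^t+1$, we get $T(2t)\le2$ and $T(2t+2)\le1$. In particular $\tmix\le2t+2$.

\emph{The test.} Accept if there is a path of length $t$ from vertex $1$ whose endpoint lies on a cycle of length $2t$, disjoint from the rest of the path. This is decided in polynomial time by color coding~\cite{AYZ}. Under $\P$, the expected number of such subgraphs is at most
\[
n^{3t-1}(d/n)^{3t}(1+T(2t))\le3n^{-\eps}.
\]

\emph{Power.} Work under $\P_{oy}$. With probability $1-o(1)$, every community has at least $n_0=\lceil n/(2q)\rceil$ vertices. Condition on the labels, and select $n_0$ vertices in each community.

Let vertex $1$ represent $o$. If a label has a representative $v$, represent each of its children in the tree by a selected neighbor of $v$ with that label, if there is one. These attempts succeed independently, each with probability at least $1-(1-q/(3n))^{n_0}\ge1/8$. Compare with a branching process with offspring law $\mathrm{Bin}(d,1/8)$. By the Paley--Zygmund inequality, with constant probability at least $\frac12(d/8)^t$ leaves are represented.

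No edge inside a community has been examined so far. The selected vertices of a leaf community have edge probability at least $\sqrt d/(8n_0)$. So the graph on them contains two independent copies of the Erd\H os--R\'enyi graph with edge probability $s/n_0$, where $s=\sqrt d/16$. In the first copy, the representative has a neighbor with probability at least $1/2$. In the second, these two vertices are joined by a path of length $2t-1$ with probability at least $cs^{2t-1}/n_0$. This follows from the second moment method and Lemma~\ref{lem:bundles}, applied with one community, $n_0$ vertices, degree $s$ and $k=\rho=1$, since $s^{2t}\le n_0$. Together the edge and the path form a cycle of length $2t$.

These events are independent for different leaves. Given that at least $\frac12(d/8)^t$ leaves are represented, the expected number that occur is at least
\[
c\Big(\frac d8\Big)^t\Big(\frac d{256}\Big)^t\frac qn=c\,\frac{d^{2t}q}{n}\,2048^{-t}\ge c'\,n^{\eps/3-\eps/6}\longrightarrow\infty .
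\]
So one of them occurs with probability $1-o(1)$, and the test accepts with constant probability. \qed

\end{document}
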